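\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sm}{\mathbf{Sm}}
\newcommand{\Cor}{\mathbf{Cor}}
\newcommand{\PST}{\mathbf{PST}}
\newcommand{\RSC}{\mathbf{RSC}}
\newcommand{\HIa}{\mathbf{HI}^{\mathrm{aff}}}
\newcommand{\Mod}{\mathbf{Mod}}
\DeclareMathOperator{\Hom}{Hom}
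\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}
\title{Structure and purity of reciprocity presheaves over a ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the part of a reciprocity presheaf that is not homotopy invariant, over an arbitrary commutative ring $A$. The absolute big de Rham--Witt presheaves carry transfers and are pro-projective among reciprocity presheaves. Modulo the presheaves that are constant on affine spaces, reciprocity presheaves are equivalent to discrete modules over the Cartier--Raynaud ring of $A$. We also show that homotopy invariance of any presheaf with transfers can be tested, locally, on affine spaces. A relative purity theorem follows. The ring $A$ may be of mixed characteristic, singular or non-reduced, and no prime is inverted.
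\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Kahn, Saito and Yamazaki \cite{KSY,KSY2} introduced reciprocity sheaves in order to bring sheaves such as $\sO$, $\Omega^q$ and $W_n\Omega^q$ into Voevodsky's theory of presheaves with transfers. Saito \cite{Sa} proved that over a perfect field they satisfy purity. His argument depends on the base being a field, and a theory over a general base is among the tasks listed in \cite{KMSY}. In this paper we work over any commutative ring $A$, for instance $\Z$ or $\Z_p$. We show that the failure of homotopy invariance is always governed by the de Rham--Witt complex.

Let $\Sm$ be the category of smooth affine $A$-schemes. Let $\PST$ be the category of presheaves on $\Sm$ with transfers along finite complete intersections. Let $\RSC\subset\PST$ consist of the presheaves whose sections have a modulus along families of rational curves (Definition \ref{def;rec}). Over a field, every reciprocity presheaf in the sense of \cite{KSY2,Sa} defines an object of $\RSC$. For $F\in\PST$ put
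\[NF(X)=\Ker\big(F(X\times\A^1)\xrightarrow{0^*}F(X)\big),\qquad
\gamma F(X)=\Hom_{\PST}(\sO^\times,F(X\times-)),\]
\[M_q(F)=N\gamma^qF(\Spec A),\qquad M(F)=\bigoplus_{q\ge0}M_q(F).\]
Thus $F$ is homotopy invariant exactly when $NF=0$.

Let $\W_S\Omega^q$ be Hesselholt's absolute big de Rham--Witt complex \cite{He4}, where $S$ runs through the sets of divisors of positive integers. Our first result is a universal property of this complex.

\begin{thm}\label{thm;univ}
The presheaves $\W_S\Omega^q$ have natural transfers and belong to $\RSC$. For $F\in\RSC$ there is a natural isomorphism
\[\varinjlim_S\Hom_{\PST}(\W_S\Omega^q,F)\simeq M_q(F),\]
and both sides are exact in $F$.
\end{thm}

The \emph{Cartier--Raynaud ring} $\sR_A$ is the graded ring of endomorphisms of the pro-object $(\W_S\Omega^*)_S$ generated by the Frobenius operators $\sF_n$, the Verschiebungs $\sV_n$, the differential $d$ and the scalars $\W(A)$. Let $J_S\subset\sR_A$ be the right ideal of operators that become zero after projection to $\W_S\Omega^*$. Let $\Mod(\sR_A)$ be the category of graded right modules $M=\bigoplus_{q\ge0}M_q$, with $d$ lowering degrees by one, in which every element is killed by some $J_S$. Finally let $\HIa\subset\RSC$ be the Serre subcategory of those $F$ with $F(\A^n)=F(\Spec A)$ for all $n$. Our main result is the following.

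\begin{thm}\label{thm;main}
For every commutative ring $A$, the functor $M$ induces an equivalence
\[\RSC/\HIa\simeq\Mod(\sR_A).\]
The functor $M:\RSC\to\Mod(\sR_A)$ has a fully faithful left adjoint $\Phi$. Every object in the image of $\Phi$ is the cokernel of a map between direct sums of presheaves $\W_S\Omega^q$, given by a matrix with entries in $\sR_A$.
\end{thm}

The next theorem relates $\HIa$ to homotopy invariance. It does not assume reciprocity.

\begin{thm}\label{thm;aff}
Let $A$ be henselian local. Let $F\in\PST$ satisfy $F(\A^n)=F(\Spec A)$ for all $n$. Then $NF(\sO^h_{X,x})=0$ for every $X\in\Sm$ and every point $x$ of its closed fibre.
\end{thm}

\begin{cor}\label{cor;aff}
Let $A$ be arbitrary. Let $K$ be a complex of Nisnevich sheaves on smooth $A$-schemes whose hypercohomology presheaves have transfers. Assume $H^*(\A^n_U,K)=H^*(U,K)$ for all $n$ and all affine \'etale $A$-schemes $U$. Then $H^*(X\times\A^1,K)=H^*(X,K)$ for all smooth $X$.
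\end{cor}

Over a field, for example, Voevodsky's category $\mathbf{DM}^{\mathrm{eff}}$ is already obtained by contracting the affine spaces $\A^n$.

We then deduce a relative purity theorem. In its statement the topology may be Zariski, Nisnevich or \'etale.

\begin{thm}\label{thm;purity}
Let $F\in\RSC$ and let $F'=\Phi M(F)\to F$ be the counit.
\begin{itemize}
\item[(1)] $NF'$ is a sheaf, and $H^i(X,NF')=0$ for $X\in\Sm$ and $i>0$.
\item[(2)] If $Z\subset X$ is a closed immersion in $\Sm$ of pure codimension $c$, then $\mathcal H^i_Z(NF')=0$ for $i\ne c$.
\item[(3)] $NF'\to NF$ is bijective on affine spaces. If $A$ is henselian local, it is also bijective on $\sO^h_{X,x}$ for every point $x$ of the closed fibre.
\end{itemize}
\end{thm}

These results concern only the failure of homotopy invariance. We prove no purity statement for homotopy invariant sheaves over a base. Saito's theorem does not extend word for word: over $\Z_p$, the reciprocity sheaf $\sO/p$ is supported on the special fibre.

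\subsection*{Earlier work}
The closest result is due to Koizumi and Miyazaki \cite{KM}. Over a perfect field of characteristic $p\ge3$, they identify $W_n\Omega^q$ with the Nisnevich sheafification of a Suslin homology presheaf with modulus. R\"ulling \cite{Ru} had described the de Rham--Witt complex of a field by additive Chow groups. In \S\ref{sec;univ} we follow their plan of making cycles into a Witt complex, and the action of Witt vectors on $NF$ also appears in \cite{KM}. Both papers rely on trace maps over a field. Over a ring we have to construct the traces, and for this we use calculations of Hesselholt, Madsen and Costeanu.

For a perfect field, the $p$-typical form of $\sR_A$ is the ring studied by Illusie and Raynaud \cite{IR}. For $K$-theory, the analogue of Theorem \ref{thm;purity}(1) is due to van der Kallen \cite{vdK}, and analogues of Proposition \ref{prop;ker} are in \cite{Da,CHWW}. The pigeonhole argument in the proof of that proposition is modelled on the method of Farrell and Hsiang \cite{FH}.

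\medbreak
The paper is organized as follows. In \S\ref{sec;rec} we define reciprocity and set up a calculus of symbols. In \S\ref{sec;aff} we prove Theorem \ref{thm;aff} and determine the kernel of $M$. In \S\ref{sec;tr} we construct the transfers on $\W_S\Omega^q$. Theorems \ref{thm;univ}, \ref{thm;main} and \ref{thm;purity} are proved in \S\ref{sec;univ}, \S\ref{sec;class} and \S\ref{sec;pur}. Two geometric lemmas are left to the Appendix.

\subsection*{Notation and conventions}
Products of schemes are taken over $A$. We write $F(R)$ for $F(\Spec R)$, and we extend presheaves by continuity to filtered colimits of smooth algebras.

A \emph{truncation set} is a finite set of positive integers closed under taking divisors. We put $S/n=\{k\mid kn\in S\}$, and write $\langle r\rangle$ for the set of divisors of $r$. Unless we speak of all truncation sets, $S$ has the form $\langle r\rangle$.

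We identify the ring of big Witt vectors $\W(R)$ with $1+\tau R[[\tau]]$, written additively, so that $[b]=1-b\tau$. Its quotient modulo $\tau^{m+1}$ is $\W_{\le m}(R)$.

\section{Reciprocity and symbols}\label{sec;rec}

\subsection{Transfers and reciprocity}

\begin{defn}
A \emph{cover} of a ring $R$ is a finite $R$-algebra of the form $R[x_1,\dots,x_n]/(f_1,\dots,f_n)$. We use the same word for its spectrum.
\end{defn}

A cover is a relative complete intersection, hence finite locally free. Covers are stable under base change, composition, finite disjoint unions and passage to open and closed subschemes.

\begin{rk}\label{rk;cover}
Let $R'=R[x_1,\dots,x_n]/J$ be finite over $R$, with $J$ finitely generated. If $f_1,\dots,f_n$ generate $J/J^2$, then $R'$ is a cover. Indeed, Nakayama's lemma gives $g\in1+J$ with $gJ\subset(f)$, and then $R'=R[x,y]/(f,gy-1)$.
\end{rk}

For $X,Y\in\Sm$, let $\Cor(X,Y)$ be the abelian group generated by the isomorphism classes of diagrams $X\leftarrow Z\to Y$ over $A$ with $Z$ a cover of $X$, subject to additivity in $Z$. Composition is by fibre product. We define $\PST$ as the category of additive presheaves on $\Cor$. We often write the transfer along a correspondence $D$ as a sum $\sum_D$ over its points.

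Norms make $\sO^\times$ and $\W_{\le m}$ into objects of $\PST$. Degrees do the same for the presheaf $\Z$ of locally constant functions. Let $C$ be $\A^1$ or $\Gm$, with coordinate $z$. The sections $(1,[z])$ and $(1,z,[z],[z^{-1}])$ define maps in $\PST$
\begin{align*}
\cl_m&:\Cor(-,\A^1)\to\Z\oplus\W_{\le m},\\
\cl_m&:\Cor(-,\Gm)\to\Z\oplus\sO^\times\oplus\W_{\le m}\oplus\W_{\le m}.
\end{align*}
They record the degree and the extreme coefficients of the characteristic polynomial of $z$. They are surjective, because these coefficients can be prescribed freely for monic polynomials of any degree greater than $2m$.

Choose generators of the $A$-algebra $\sO(X)$. A morphism $h:T\times C\to X$ has \emph{degree $\le e$} if the pullbacks of the generators involve only powers $z^j$ with $|j|\le e$.

\begin{defn}\label{def;rec}
An integer $\nu\ge1$ is a \emph{modulus} for $a\in F(X)$ if the following holds for both choices of $C$, all $T\in\Sm$ and all $e\ge1$. If $h:T\times C\to X$ has degree $\le e$ and $D\in\Cor(T,C)$ satisfies $\cl_{\nu e}(D)=0$, then $D^*h^*a=0$. Here $D$ is viewed as a correspondence from $T$ to $T\times C$. We let $\RSC\subset\PST$ be the full subcategory of presheaves all of whose sections have a modulus.
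\end{defn}

The existence of a modulus does not depend on the generators. The category $\RSC$ is stable under subobjects, quotients, direct sums and the operation $F\mapsto F^Y:=F(Y\times-)$.

\begin{rk}
Let $A$ be a field and let $F$ be a reciprocity presheaf in the sense of \cite{Sa}. Taking the cycle of a cover makes $F$ an object of our $\PST$. We check that it lies in $\RSC$. Let $\overline X$ be the projective closure of $X$ and $H$ the hyperplane at infinity. A section $a\in F(X)$ factors through $h_0(\overline X,\nu H)$ for some $\nu$. If $\cl_{\nu e}(D)=0$, the cycle of $D$ is $\operatorname{div}(f/g)$, where $f,g$ are monic and $f/g\equiv1$ to order $\nu e+1$ along $\PP^1-C$. The cycle $sf+(1-s)g=0$, followed by $h$, is then an admissible homotopy with values in $(\overline X,\nu H)$. Hence $D^*h^*a=0$.
\end{rk}

Let $T=\Spec R$ and let $\delta\in R[u]$ be monic of positive degree. Put
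\begin{equation}\label{eq;Dk}
D_k=\{u\delta^k+1=0\}-\{\delta^k+1=0\}.
\end{equation}
This is a correspondence from $T$ to $\Spec R[u,1/\delta]$. For $k>m$ it has the same class $\cl_m$ as the zero section of $\A^1$.

\begin{lemma}\label{lem;inj}
For $F\in\RSC$, the map $F(R[u])\to F(R[u,1/\delta])$ is injective.
\end{lemma}
\begin{proof}
If $a$ is in the kernel, then $a(0)=D_k^*a=0$ for $k$ large. Apply this over $R[u]$ to $a(u+u')$ and $\delta(u+u')$, with $u'$ as the variable.
\end{proof}

\subsection{Symbols}
Consider the functors from $\RSC$ to abelian groups that are direct summands of an evaluation functor $F\mapsto F(X)$. They are exact and commute with direct sums. Let $\sC$ be the opposite of the category they form. We write $F(U)$ for the value of $U\in\sC$ on $F$, and we regard $X\in\Sm$ as an object of $\sC$.

Put $F^U(X)=F^X(U)$ and $F(U\otimes U')=F^U(U')$. A morphism $\beta$ of $\sC$ induces a morphism of $\RSC$ between the corresponding presheaves $F^U$. By naturality, $1\otimes\beta$ therefore commutes with $\alpha\otimes1$ for every $\alpha$. So the product of schemes extends to a symmetric monoidal structure on $\sC$, with unit $\one=\Spec A$.

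By reciprocity, every section of $F$ on $\A^1$ or $\Gm$ factors through some $\cl_m$. The decompositions of the targets of $\cl_m$ thus give decompositions in $\sC$
\begin{equation}\label{eq;dec}
\A^1=\one\oplus I,\qquad\Gm=\one\oplus G\oplus I\oplus I^-,
\end{equation}
where $I^-\simeq I$ and
\[F(I)=\varinjlim_m\Hom(\W_{\le m},F),\qquad F(G)=\Hom(\sO^\times,F).\]
Hence $NF=F^I$, $\gamma F=F^G$ and $M_q(F)=F(I\otimes G^{\otimes q})$. In particular $M_q$ is exact.

For $T=\Spec R\in\Sm$, each $w\in\W(R)$ defines a morphism $w:T\to I$, and each $u\in R^\times$ defines a morphism $\{u\}:T\to G$. Both constructions are additive and compatible with transfers. The projections of $\Gm$ onto $I$ and $G$ are $[z]$ and $\{z\}$.

Multiplication on $\A^1$ makes $I$ a commutative ring object. The map $\W(R)\to\Hom(T,I)$ is a ring homomorphism, since the product of Witt vectors computes the characteristic polynomial of a tensor product. We multiply symbols by means of the diagonal of $T$. The symbol
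\begin{equation}\label{eq;symb}
[z]\{u_1\}\cdots\{u_q\}:\Gm^{q+1}\to I\otimes G^{\otimes q}
\end{equation}
is a split epimorphism.

\begin{lemma}\label{lem;symb}
\begin{itemize}
\item[(1)] $\{u\}\{v\}=-\{v\}\{u\}$ and $\{u\}\{u\}=\{-1\}\{u\}$.
\item[(2)] There is a unique morphism $d:I\to I\otimes G$ with $d[z]=[z]\{z\}$.
\end{itemize}
\end{lemma}
\begin{proof}
For $a\in F(\Gm)$, let $a^+$ and $a^-$ be its components in $F(I)$ and $F(I^-)$. In both parts $m$ is large with respect to the sections considered.

(1) Take $c\in F(G\otimes G)$ and put $a=(\{z\}\{z\})^*c$. Choose $D\in\Cor(\Spec A,\Gm)$ with $\cl_m(D)=(0,1,[1],[1])$. The correspondence $z\mapsto\sum_{\zeta\in D}z\zeta$ has class $(0,1,[z],[z^{-1}])$, so it sends $a$ to $a^++a^-$. As $D$ has degree $0$ and norm $1$,
\[\sum_{\zeta\in D}\{z\zeta\}\{z\zeta\}=\sum_{\zeta\in D}\{\zeta\}\{\zeta\}.\]
Thus $a^++a^-$ is constant, hence zero. Since $a(1)=0$, we get $a\in F(G)$, and so $a(uv)=a(u)+a(v)$. This is the first identity.

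The first identity gives $\{y\}\{y^2\}=2\{y\}\{y\}=0$. Summing over the cover $y^2=u$ yields $\{-u\}\{u\}=0$, which is the second identity.

(2) Take $c\in F(I\otimes G)$ and put $a=([z]\{z\})^*c$. We must show $a\in F(I)$. Choose $D$ with $\cl_m(D)=(0,1,[1],0)$. Then $a^+$ is the pullback of $c$ by
\[\sum_{\zeta\in D}[z\zeta]\{z\zeta\}=\Big(\sum_{\zeta\in D}[\zeta]\Big)[z]\{z\}+[z]\sum_{\zeta\in D}[\zeta]\{\zeta\}.\]
The first term pulls $c$ back to $a$. The second factors through $[z]$, so it pulls $c$ back into $F(I)$.
\end{proof}

\section{Homotopy invariance on affine spaces}\label{sec;aff}

In this section we prove Theorem \ref{thm;aff}, its corollary and the following.

\begin{prop}\label{prop;ker}
For $F\in\RSC$, we have $M(F)=0$ if and only if $F\in\HIa$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm;aff}]
Let $B$ be a henselian local ring that is a filtered colimit of smooth $A$-algebras. Call $B$ \emph{good} if $NF(\A^n_B)=0$ for all $n\ge0$. By assumption $A$ is good.

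Let $B$ be good, let $Y$ be smooth of relative dimension one over $B$, and let $x$ be a point of its closed fibre. We claim that $\sO^h_{Y,x}$ is good. We may replace $Y$ by an \'etale neighbourhood of $x$ and $F$ by $F^{\A^n}$. It is therefore enough to show that every $a\in NF(Y)$ vanishes near $x$.

By Lemma \ref{lem;curve} we may assume there is a cover $\pi:Y\to\A^1_B$ that is \'etale at $x$. Let $\beta_1,\dots,\beta_r$ generate $\sO(Y)$ as a module over $B[u]$. Write $a=a(y,t)$, so that $a(y,0)=0$. Define
\[b(u,\alpha_1,\dots,\alpha_r,t)=\sum_{\pi(y)=u}a\Big(y,\;t\sum_i\alpha_i\beta_i(y)\Big).\]
This is an element of $NF(\A^{1+r}_B)$, so $b=0$.

Let $U$ be an affine neighbourhood of $x$ on which $\pi$ is \'etale. The diagonal copy of $U$ is open and closed in $Y\times_{\A^1_B}U$. Write its idempotent as $\sum\beta_i\otimes\alpha_i$ with $\alpha_i\in\sO(U)$, and pull $b$ back along $(\pi,\alpha_1,\dots,\alpha_r)$. The diagonal contributes $a|_U$. Its complement maps to $t=0$ and contributes zero. Hence $a|_U=0$, which proves the claim.

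A smooth scheme of relative dimension $n\ge1$ is locally \'etale over $\A^n$, and $n$ applications of the claim prove the theorem for it. If $n=0$, then $\sO^h_{X,x}$ is a retract of $\sO^h_{X\times\A^1,(x,0)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor;aff}]
Apply the theorem to $H^i(-,K)$ over each henselization of $A$. It shows that all Nisnevich stalks of $NH^i(-,K)$ vanish. These are the stalks of the cohomology sheaves of the cone of $K|_X\to R\mathrm{pr}_*(K|_{X\times\A^1})$.
\end{proof}

For Proposition \ref{prop;ker} we need a lemma.

\begin{lemma}\label{lem;II}
Let $F\in\RSC$. If $F(I)=F(I\otimes G)=0$, then $F(I\otimes I)=0$.
\end{lemma}
\begin{proof}
Take $b\in F(I\otimes I)\subset F(\Gm^2)$, with modulus $\nu$ for the generators $x^{\pm1},y^{\pm1}$. For a cover $H$ of $\Spec A$ contained in $\Gm^2$, let $H*b$ be the sum over $H$ of the translates of $b$. Fix an odd prime $\ell>\nu^2$. Put
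\[H_k=\{(\zeta,\zeta^k)\mid\zeta\in\mu_\ell\}\qquad(0\le k<\ell),\]
and let $\mu_\ell'\subset\mu_\ell$ be the zero scheme of the $\ell$-th cyclotomic polynomial.

Correspondences to $\Gm$ with the same characteristic polynomial are equal in $\sC$. Hence $\mu_\ell=\{1\}+\mu'_\ell$. Likewise, the sum of the maps $\zeta\mapsto\zeta^k$ on $\Gm$ equals the cover $\prod_k(y-\zeta^k)=0$. Over $\mu'_\ell$ this polynomial is $y^\ell-1$. Therefore
\[\sum_kH_k*b=\ell b+(\mu'_\ell\times\mu_\ell)*b.\]
For $m<\ell$, translation by $\mu_\ell$ on $\Gm$ has class $\cl_m=\ell\cdot(1,z,0,0)$. On a section that factors through $\cl_m$, it thus acts as $\ell$ times the projection to $\one\oplus G$. Applying this in the variable $y$ shows that the last term vanishes. So
\begin{equation}\label{eq;ell}
\ell b=\sum_kH_k*b.
\end{equation}

Fix $k$. By the pigeonhole principle there is a nonzero $\lambda\in\Z^2$ with $|\lambda_i|\le\sqrt\ell$ and $\lambda_2\equiv k\lambda_1\pmod\ell$. Dividing by a common factor, we may take $\lambda$ primitive. Viewed as a cocharacter, it maps $\mu_\ell$ isomorphically onto $H_k$. Choose coordinates $(s,t)$ on the torus such that $\lambda$ is the $s$-axis.

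By Definition \ref{def;rec}, the section $b$ factors in the variable $s$ through $\cl_m$ for some $m\le\nu\sqrt\ell<\ell$. In the coordinates $(s,t)$ we therefore have
\[H_k*b\in F\big((\one\oplus G)\otimes\Gm\big)=F\big((\one\oplus G)\otimes(\one\oplus G)\big),\]
where the equality holds by hypothesis. So $H_k*b$ is a sum of a constant and of pullbacks along $\{s\}$, $\{t\}$ and $\{s\}\{t\}$.

Now write $s$ and $t$ as monomials in $x,y$ and expand. Each term either depends on at most one of $x,y$, or lies in $F(G\otimes G)$. Hence, in the original coordinates, the component of $H_k*b$ in $F(I\otimes I)$ is zero. By \eqref{eq;ell} we get $\ell b=0$. Using two different primes gives $b=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop;ker}]
Assume $M(F)=0$. Lemma \ref{lem;II}, applied to each $\gamma^qF$, gives $M(NF)=0$. By induction $F(I^{\otimes n})=0$ for all $n\ge1$, so $F\in\HIa$ by \eqref{eq;dec}.

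For the converse, consider $[z]\,d[u_1]\cdots d[u_q]:\A^{q+1}\to I\otimes G^{\otimes q}$. It vanishes on $z=0$. On the torus it differs from \eqref{eq;symb} by an automorphism, so it is a split epimorphism. Thus $M_q(F)$ injects into $NF(\A^q)$.
\end{proof}

\section{Transfers on the de Rham--Witt complex}\label{sec;tr}

In this section rings are arbitrary, and we prove the following.

\begin{thm}\label{thm;tr}
For every cover $R\to R'$ there are maps $\Tr:\W_S\Omega^q_{R'}\to\W_S\Omega^q_R$ with these properties.
\begin{itemize}
\item[(1)] They are compatible with base change, composition and disjoint unions.
\item[(2)] They are $\W_S\Omega^*_R$-linear and commute with restriction, $\sF_n$, $\sV_n$ and $d$.
\item[(3)] In degree $0$ they are induced by the norm on $1+\tau R'[[\tau]]$. For a unit $b$ we have $\Tr\dlog[b]=\dlog[\Nm b]$.
\end{itemize}
\end{thm}

\subsection{Recollections}\label{ss;rec}
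We use the following known results.

\medbreak\noindent
(W1) A \emph{Witt complex} over $R$ is a system of anticommutative graded rings $E^*_S$, indexed by all truncation sets and equipped with restriction maps. It carries compatible ring maps $\W_S(R)\to E^0_S$, derivations $d$, ring maps $\sF_n:E_S\to E_{S/n}$ and additive maps $\sV_n:E_{S/n}\to E_S$. The last two extend the operators on Witt vectors and are multiplicative in $n$. With $\eta=\dlog[-1]$, one requires
\begin{gather*}
dd=\eta d,\qquad\sF_n\sV_n=n,\qquad\sF_k\sV_n=\sV_n\sF_k\ \text{ if }(k,n)=1,\\
x\sV_n(y)=\sV_n(\sF_n(x)y),\qquad\sF_nd\sV_n=d+(n-1)\eta,\qquad\sF_nd[b]=[b]^{n-1}d[b].
\end{gather*}
The initial Witt complex is $\W_S\Omega^*_R$. It is spanned by the elements $w_0dw_1\cdots dw_q$ with $w_i\in\W_S(R)$ \cite[Th.~B]{He4}. The forms $\dlog[u]$ are closed and fixed by $\sF_n$. One has $d\sF_n=n\sF_nd$ and $\sV_nd=nd\sV_n$. Hence, for a prime $\ell$,
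\begin{equation}\label{eq;FdV}
\sF_\ell d\sV_n=\begin{cases}(d+(\ell-1)\eta)\sV_{n/\ell}&\text{if }\ell\mid n,\\
i\,d\sV_n\sF_\ell+j\,\sV_n\sF_\ell d&\text{if }i\ell+jn=1.\end{cases}
\end{equation}

\medbreak\noindent
(W2) The functor $\W_S$, for any truncation set, preserves \'etale maps, \'etale coverings and tensor products of \'etale algebras. For $R\to R'$ \'etale, the squares given by restriction and by $\sF_n$ are cocartesian \cite{vdK,Bo}. Moreover $\W_S\Omega^*_{R'}=\W_S(R')\otimes_{\W_S(R)}\W_S\Omega^*_R$ \cite[Th.~C]{He4}.

\medbreak\noindent
(W3) The groups $\TR^{\langle r\rangle}_q(R)=\pi_q\mathrm{THH}(R)^{C_r}$ carry the same operators, and there is a compatible map $\lambda:\W_S\Omega^q_R\to\TR^S_q(R)$, bijective for $q=0$; see the introduction of \cite{He4}. They commute with filtered colimits. They satisfy \'etale base change as in (W2), by the argument of \cite[Pr.~6.2.4]{He1}.

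Since $\TR$ is defined on exact categories \cite{DM}, restriction of scalars gives transfers for finite locally free algebras. These have properties (1) and (2) of Theorem \ref{thm;tr}. They are compatible with the trace map $K_1\to\TR_1$, which sends a unit $b$ to $\dlog[b]$ \cite{GH}.

\medbreak\noindent
(W4) Let $E$ be $\W\Omega$ or $\TR$, and let $p$ be a prime. Tensoring $E_S(R)$ with $\Z_{(p)}$ amounts to replacing $R$ by $R_{(p)}$. Let $R$ be a $\Z_{(p)}$-algebra and $r=p^vr'$ with $p\nmid r'$. The maps $\sF_j$ for $j\mid r'$, followed by restriction, identify $E_{\langle r\rangle}(R)$ with a product of copies of $E_{\langle p^v\rangle}(R)$. This is the usual splitting by idempotents of $\W(\Z_{(p)})$; see \cite{HM1,HM2}.

Every element of $E_{\langle p^v\rangle}(R[z])$ is uniquely a finite sum
\begin{equation}\label{eq;poly}
\sum_{j\ge0}\alpha_j[z]^j+\sum_{j\ge1}\beta_j[z]^{j-1}d[z]
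+\sum_{\substack{1\le s\le v\\ j\ge1,\ p\nmid j}}\big(\sV_{p^s}(\alpha_{s,j}[z]^j)+d\sV_{p^s}(\beta_{s,j}[z]^j)\big)
\end{equation}
with coefficients in $E(R)$ at the appropriate levels. For $p$ odd this is \cite[Th.~B and C]{HM3}. For $p=2$ see \cite{Co} and \cite[\S2]{He3}.

\subsection{Weights}
A \emph{monomial of degree $j$} over $R[z^{\pm1}]$ is a form $\omega[z]^j$ or $\omega[z]^j\dlog[z]$, where $\omega$ comes from $R$. Over $R[z]$ we allow the first kind for $j\ge0$, and the second, read as $\omega[z]^{j-1}d[z]$, for $j>0$. A \emph{basic form of weight $j/n$} is a form $\sV_n(c)$ or $d\sV_n(c)$ with $c$ a monomial of degree $j$.

A basic form of level $\langle r\rangle$ and weight $k=j/n>0$ equals $\rho([z])$, where $\rho$ is one of
\begin{equation}\label{eq;rho}
\sV_n\omega\sF_j,\qquad\sV_n\omega\sF_jd,\qquad d\sV_n\omega\sF_j,\qquad d\sV_n\omega\sF_jd.
\end{equation}
The source of $\rho$ is $\W_{\langle kr\rangle}$, a quotient of $\W_{\le kr}$. The same holds in negative weights with $z^{-1}$ in place of $z$. Basic forms of weight $0$ have the shape $\omega$ or $\omega\dlog[z]$.

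\begin{lemma}\label{lem;wt}
Basic forms span $\W_S\Omega^*_{R[z]}$ and $\W_S\Omega^*_{R[z^{\pm1}]}$. For $a\in\W_S\Omega^*(X)$ there is an integer $\kappa$ with the following property. If $h:T\times C\to X$ has degree $\le e$, then $h^*a$ is a sum of basic forms with weights in $[-\kappa e,\kappa e]$.
\end{lemma}
\begin{proof}
Say that a form has weight $k$ if it is a sum of basic forms of weight $k$. By (W1), $d$ preserves weights, $\sV_n$ divides them by $n$, and $\sF_n$ multiplies them by $n$. Consider the formulas
\[\sV_n(c)\,y=\sV_n(c\,\sF_ny),\qquad d\sV_n(c)\,y=d(\sV_n(c)y)\pm\sV_n(c)\,dy.\]
They show that weights add under multiplication, first when $y$ is a monomial and then in general.

If $f$ involves only exponents in $[-e,e]$, then $1-f\tau$ is a convergent product of factors $1-bz^j\tau^n$ with $|j|\le ne$. So $[f]$ is a sum of forms with weights in $[-e,e]$. Both assertions follow, because every form is a sum of products of elements $\sV_n[f]$ and $d\sV_n[f]$.
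\end{proof}

\begin{lemma}\label{lem;TR}
\begin{itemize}
\item[(1)] $\lambda$ is injective if $R$ is ind-smooth over $\Z$.
\item[(2)] $\TR^S_*(R[z])$ is spanned by constants and by elements $\rho([z])$, where $\rho$ is composed of Frobenius, Verschiebung, $d$ and scalars from $\TR_*(R)$.
\item[(3)] The map $\omega\mapsto\omega\dlog[z]$ is injective on $\W_S\Omega^*_R$.
\end{itemize}
\end{lemma}
\begin{proof}
All three statements can be checked after localizing at a prime $p$. By (W4) we may then take $S=\langle p^v\rangle$. Statement (2) follows from \eqref{eq;poly}. If $\omega\dlog[z]=0$, then (W2) gives $\omega[z]^jd[z]=0$ over $R[z]$ for some $j$. So (3) follows from the uniqueness in \eqref{eq;poly}.

For (1), first let $R=\Z_{(p)}$. The source vanishes in degrees above $1$, and in degree $1$ it is $\bigoplus_{1\le s\le v}\Z/p^s\cdot d\sV_{p^s}(1)$ \cite{He4}. The group $\TR_1$ has the same description, by \cite{He2} for $p$ odd and by \cite{He3} for $p=2$. Formula \eqref{eq;poly} extends injectivity to polynomial rings. \'Etale base change extends it to smooth algebras, and we pass to filtered colimits.
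\end{proof}

\subsection{Construction of the traces}

\begin{proof}[Proof of Theorem \ref{thm;tr}]
We first show that the transfer on $\TR$ along a cover $R\to R'$ preserves the image of $\lambda$.

If the cover is \'etale, this follows from (W2), linearity and the case of degree $0$. If $R'=R[z]/(f)$ with $f$ monic, then $\W_S\Omega^*_{R'}$ is spanned by constants and forms $\rho([z])$, by Lemma \ref{lem;wt}. The transfer of $\rho([z])$ is $\rho(\Tr[z])$, which lies in the image.

In general, take $R[u]\to R''$ and $\delta$ as in Lemma \ref{lem;def}. Given a form $\omega$ on $R'$, extend it by zero to $R''/u$ and lift it to $R''$. Let $c\in\TR^S_*(R[u])$ be the transfer of the lift, so that $c(0)$ is the transfer of $\omega$. By Lemma \ref{lem;TR}(2), we have $c(0)=D_k^*c$ for $k$ large, with $D_k$ as in \eqref{eq;Dk}. Here we use that $\Tr[u]$ is the usual trace of Witt vectors, which is checked on ghost components for the universal monic polynomial. The restriction of $c$ to $R[u,1/\delta]$ lies in the image of $\lambda$ by the \'etale case. Hence so does $D_k^*c$, by the case of one monic equation.

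By Lemma \ref{lem;TR}(1), this defines $\Tr$ when $R$ is ind-smooth over $\Z$. We extend it to all rings by henselian lifting, in the spirit of the appendix to \cite{EHKSY}. Choose a henselian surjection $P\to R$ with $P$ ind-smooth, for instance by henselizing a polynomial ring. By Lemma \ref{lem;def}(1) and the lifting of idempotents, $R'$ lifts to a cover $P'$ of $P$. A form $\omega$ on $R'$ lifts to a form $\tilde\omega$ on $P'$. We define $\Tr\omega$ as the image of $\Tr\tilde\omega$.

Let $(P_i,P'_i,\tilde\omega_i)$, for $i=1,2$, be two such lifts. Put
\[Q=P_1\times_RP_2,\qquad Q'=P'_1\times_{R'}P'_2.\]
By Milnor patching, $Q'$ is finite projective over $Q$ and $Q'\otimes_QP_i=P'_i$. The kernel of $Q\to P_2$ lies in the Jacobson radical. Lifting a presentation of $P'_2$ and using Nakayama's lemma and Remark \ref{rk;cover}, we see that $Q'$ is a cover of $Q$.

For a surjection of rings with kernel $K$, the universal property describes the kernel on $\W\Omega$. It is the smallest system of ideals that contains $\W(K)$ and is stable under all the operators. The surjection $Q'\to P'_1$ maps $\Ker(Q'\to P'_2)$ onto $\Ker(P'_1\to R')$, so the same holds for forms. Hence some form on $Q'$ maps to both $\tilde\omega_1$ and $\tilde\omega_2$. Lift $Q'$ and this form to an ind-smooth ring. Base change to $P_1$ and $P_2$ then shows that the two definitions agree.

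So $\Tr$ is well defined, and it is compatible with base change and with $\lambda$. Each remaining identity can be lifted to an ind-smooth base $P$ and checked in $\TR(P)$. This gives (1) and (2). In (3), the first assertion is checked on ghost components, as $P$ is torsion free. The second is Zariski local on $P$, and over a local ring the transfer on $K_1$ takes a unit to its norm.
\end{proof}

\begin{cor}\label{cor;dRW}
\begin{itemize}
\item[(1)] $\W_S\Omega^q\in\RSC$.
\item[(2)] The map $\omega\mapsto\omega\dlog[z]$ is an isomorphism $\W_S\Omega^{q-1}\to\gamma\W_S\Omega^q$.
\item[(3)] The form $\xi_q=[z]\dlog[u_1]\cdots\dlog[u_q]$ lies in $M_q(\W_S\Omega^q)$ and generates $\W_S\Omega^q$ in $\PST$.
\end{itemize}
\end{cor}
\begin{proof}
By Theorem \ref{thm;tr}, we have $D^*\rho([z])=\rho(D^*[z])$ for $\rho$ as in \eqref{eq;rho}. So the transfer of a basic form along $D$ depends on only one of the four components of the class of $D$. The four kinds of forms, namely $\omega$, $\omega\dlog[z]$, positive weight and negative weight, thus lie in the four summands given by \eqref{eq;dec}. With Lemmas \ref{lem;wt} and \ref{lem;TR}(3), this proves (2). It also shows that $\kappa r$ is a modulus for $a$ when $S=\langle r\rangle$, which proves (1).

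The first assertion of (3) follows from (2). Given $w_0,\dots,w_q\in\W_S(T)$, choose $D_i\in\Cor(T,\Gm)$ with $D_i^*[z]=w_i$. Then $w_0dw_1\cdots dw_q$ is the transfer of $[z_0]d[z_1]\cdots d[z_q]$ along $D_0\times_T\dots\times_TD_q$. That form is the pullback of $\xi_q$ by an automorphism of the torus.
\end{proof}

\section{The universal property}\label{sec;univ}

For $T=\Spec R\in\Sm$, put $\E^q(T)=\Hom_\sC(T,I\otimes G^{\otimes q})$. By Lemma \ref{lem;symb}(1), $\E^*(T)$ is an anticommutative graded $\W(R)$-algebra.

The operators $\sF_n$ and $\sV_n$ on Witt vectors commute with transfers. They therefore define endomorphisms of $I$, with
\[\sF_n[z]=[z^n],\qquad\sV_n[z]=\sum_{y^n=z}[y].\]
These endomorphisms and the morphism $d$ of Lemma \ref{lem;symb}(2) act on $\E^*(T)$ through the factor $I$. Note that $\dlog[u]=[1]\{u\}$.

We say that $a\in M_q(F)$ has \emph{level $S$} if $\sV_n^*a=0$ and $(d\sV_n)^*a=0$ for all $n\notin S$. The second condition is void for $q=0$. Every $a$ has some level, because $a$ and $d^*a$ factor in the first variable through some $\W_{\le m}$.

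\begin{thm}\label{thm;theta}
If $a\in M_q(F)$ has level $S$, there is a unique morphism $\theta_a:\W_S\Omega^q\to F$ in $\PST$ with $\theta_a(\xi_q)=a$.
\end{thm}

We need one lemma. Give $\E^q(T)$ the coarsest topology for which all the maps $\alpha\mapsto\alpha^*a$ to the discrete groups $F(T)$ are continuous. The operators above, multiplication by a fixed element and the map $\W(R)\to\E^0(T)$ are continuous. For any truncation set $S$, let $\mathfrak a_S$ be the closure of $\sum_{n\notin S}(\sV_n\E^*(T)+d\sV_n\E^*(T))$.

\begin{lemma}\label{lem;witt}
The quotients $\E^*(T)/\mathfrak a_S$ form a Witt complex over $R$.
\end{lemma}
\begin{proof}
We first check the identities of (W1) in $\E^*(T)$. Each comes from an equality of morphisms in $\sC$. Since \eqref{eq;symb} and $\Gm\to\A^1$ are split epimorphisms in $\sC$, it suffices to test them on symbols of units.

The relations among the $\sF_n$ and $\sV_n$ hold because they hold for Witt vectors. Multiplicativity of $\sF_n$ is clear. The projection formula is the identity $[x]\sV_n[y]=\sV_n[x^ny]$. The Leibniz rule follows from $\{zz'\}=\{z\}+\{z'\}$ and anticommutativity. Next,
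\begin{align*}
dd[z]&=[z]\{z\}\{z\}=\eta\,d[z],\\
\sF_nd[z]&=[z^n]\{z\}=[z]^{n-1}d[z],\\
\sF_nd\sV_n[z]&=\sum_{y^n=z}[z]\{y\}=[z]\{(-1)^{n-1}z\}=(d+(n-1)\eta)[z].
\end{align*}
In the same way $d\sF_n=n\sF_nd$ and $\sV_nd=nd\sV_n$, so \eqref{eq;FdV} holds.

By these relations, $\mathfrak a_S$ is an ideal stable under $d$, and we have $\sF_n\mathfrak a_S\subset\mathfrak a_{S/n}$ and $\sV_n\mathfrak a_{S/n}\subset\mathfrak a_S$. Being closed, $\mathfrak a_S$ contains the image of the kernel of $\W(R)\to\W_S(R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm;theta}]
Uniqueness follows from Corollary \ref{cor;dRW}(3). The map $\alpha\mapsto\alpha^*a$ kills $\mathfrak a_S$. By Lemma \ref{lem;witt} and (W1) we obtain
\[\theta_a:\W_S\Omega^q(T)\to\E^q(T)/\mathfrak a_S\to F(T).\]
This map is natural for morphisms in $\Sm$ and sends $\xi_q$ to $a$.

It remains to treat transfers. For a correspondence $T\leftarrow Z\xrightarrow{h}Y$ and $\omega\in\W_S\Omega^q(Y)$, put
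\[\Delta(Z,h,\omega)=Z^*\theta_a(\omega)-\theta_a(Z^*\omega)\in F(T).\]
This is additive in $Z$ and compatible with base change in $T$. For a morphism $g$ in $\Sm$ we have $\Delta(Z,gh,\omega)=\Delta(Z,h,g^*\omega)$. We must show $\Delta=0$.

Suppose first that $Z\to T$ is \'etale. Then we may take $Y=Z$. By (W2) we may assume $\omega=w\omega_0$, with $w$ a Witt vector on $Z$ and $\omega_0$ a form on $T$. The projection formula holds in $\E^*$ and in $\W_S\Omega^*$. So both terms of $\Delta$ equal $\theta_a(\Tr(w)\omega_0)$.

Now let $Z$ be arbitrary. Forms extend along closed immersions, so we may assume that $Y$ is an affine space. By Lemma \ref{lem;def} there is a cover $\mathcal Z$ of $T\times\A^1$, \'etale where a monic polynomial $\delta$ is invertible, whose fibre at $0$ is a disjoint union $Z\sqcup Z_1$. Map this fibre to $Y\times\A^1$ by $(h,1)$ on $Z$ and by $(0,0)$ on $Z_1$. As the target is an affine space, the map extends to $\tilde h:\mathcal Z\to Y\times\A^1$.

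Let $t$ be the last coordinate of $Y\times\A^1$. By the \'etale case, $\Delta(\mathcal Z,\tilde h,[t]\omega)$ vanishes where $\delta$ is invertible. By Lemma \ref{lem;inj} it vanishes. Its value at $0$ is $\Delta(Z,h,\omega)$, because $[t]\omega$ restricts to $\omega$ on $t=1$ and to zero on $t=0$.
\end{proof}

Theorem \ref{thm;univ} now follows. Evaluation at $\xi_q$ is injective by Corollary \ref{cor;dRW}(3) and surjective by Theorem \ref{thm;theta}.

\section{Classification}\label{sec;class}

In this section we prove Theorem \ref{thm;main}. By Theorem \ref{thm;tr}(2), the elements of $\sR_A$ commute with transfers. Through Theorem \ref{thm;univ}, composition therefore makes $M(F)$ an object of $\Mod(\sR_A)$.

Let $P_{S,q}$ be the module with $(\sR_A/J_S)^{q-i}$ in degree $i$, for $0\le i\le q$. It lies in $\Mod(\sR_A)$, since each $\rho\in\sR_A$ satisfies $\rho J_{S'}\subset J_S$ for some $S'$. A map from $P_{S,q}$ to a module $M$ is the same as an element of $M_q$ killed by $J_S$. So the modules $P_{S,q}$ generate $\Mod(\sR_A)$.

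\begin{lemma}\label{lem;P}
\begin{itemize}
\item[(1)] The map $\rho\mapsto\rho([z])$ is a bijection $\sR_A/J_S\to N\W_S\Omega^*(A)$.
\item[(2)] $M(\W_S\Omega^q)=P_{S,q}$.
\item[(3)] For $F\in\RSC$, the map $\Hom(\W_S\Omega^q,F)\to\Hom(P_{S,q},M(F))$ is bijective.
\end{itemize}
\end{lemma}
\begin{proof}
The forms $\dlog[u]$ are closed and fixed by Frobenius. Hence
\begin{equation}\label{eq;rxi}
\rho(\xi_i)=\rho([z])\dlog[u_1]\cdots\dlog[u_i]\qquad(\rho\in\sR_A).
\end{equation}
The map in (1) is surjective by Lemma \ref{lem;wt}. If $\rho([z])$ vanishes at level $S$, so does every $\rho(\xi_i)$. Then $\rho\in J_S$ by Corollary \ref{cor;dRW}(3). This proves (1).

By Corollary \ref{cor;dRW}(2), we have $M_i(\W_S\Omega^q)=N\W_S\Omega^{q-i}(A)$. So (2) follows from (1) and \eqref{eq;rxi}.

The map in (3) is injective by Corollary \ref{cor;dRW}(3). For $a\in M_q(F)$, the construction of $\theta_a$ gives $a\cdot\sV_n=\sV_n^*a$ and $a\cdot d\sV_n=(d\sV_n)^*a$. The operators $\sV_n$ and $d\sV_n$ lie in $J_S$ for $n\notin S$. Thus an element killed by $J_S$ has level $S$, and Theorem \ref{thm;theta} gives surjectivity.
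\end{proof}

Together with \eqref{eq;poly}, part (1) gives a normal form for $\sR_A/J_S$ at every prime.

\begin{proof}[Proof of Theorem \ref{thm;main}]
Write a module $L$ as the cokernel of a map between direct sums of modules $P_{S,q}$. By Lemma \ref{lem;P}, this map comes from a unique map between the corresponding sums of presheaves $\W_S\Omega^q$, and its entries lie in $\sR_A$. Let $\Phi(L)$ be the cokernel of the latter map.

By Lemma \ref{lem;P}(3), we have $\Hom(\Phi(L),F)=\Hom(L,M(F))$. So $\Phi$ is left adjoint to $M$. Since $M$ is exact and commutes with direct sums, Lemma \ref{lem;P}(2) shows that the unit $L\to M\Phi(L)$ is an isomorphism. Thus $\Phi$ is fully faithful.

It follows that $M$ takes the counit $\Phi M(F)\to F$ to an isomorphism. By Proposition \ref{prop;ker}, the kernel and cokernel of the counit lie in $\HIa$, and $M$ kills $\HIa$. Hence $M$ and $\Phi$ induce mutually inverse equivalences.
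\end{proof}

\section{Relative purity}\label{sec;pur}

In this section we prove Theorem \ref{thm;purity}. For $F\in\RSC$, the ring structure of $I$ makes $NF(R)$ a $\W(R)$-module, with $[b]$ acting by $z\mapsto bz$. By reciprocity, $NF(R)$ is the union of the submodules $N_m$ on which $\W(R)$ acts through $\W_{\le m}(R)$. For any module $N=\bigcup N_m$ of this kind and any \'etale map $R\to R'$, put
\[N_{R'}=\varinjlim_mN_m\otimes_{\W_{\le m}(R)}\W_{\le m}(R').\]
By (W2), this functor is exact and commutes with direct sums.

\begin{lemma}\label{lem;bc}
If $F'$ is in the image of $\Phi$, then $NF'(R)_{R'}\to NF'(R')$ is bijective.
\end{lemma}
\begin{proof}
Both sides commute with cokernels and direct sums, so we may take $F'=\W_S\Omega^q$. By (W4), we may localize at a prime $p$ and assume $S=\langle p^v\rangle$.

A Witt vector $w$ acts by $\rho([z])\mapsto\rho(w[z])$. In \eqref{eq;poly}, the terms with $j>0$ and coefficients $\alpha$ therefore form a submodule, and the quotient is described by the coefficients $\beta$. On each coefficient of the submodule and of the quotient, $w$ acts as multiplication by $\sF_j(w)$. For such modules the assertion is (W2).
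\end{proof}

\begin{lemma}\label{lem;reg}
For $F\in\RSC$, the sequence $[t_1],\dots,[t_n]$ is weakly regular on $NF(A[t_1,\dots,t_n])$.
\end{lemma}
\begin{proof}
The presheaf $K_i(T)=NF(\A^i\times T)/([t_1],\dots,[t_i])$ belongs to $\RSC$. By Lemma \ref{lem;inj}, the group $K_i(\A^{n-i})$ injects into the group of sections on the locus where $t_{i+1}$ is invertible. There $[t_{i+1}]$ acts invertibly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm;purity}]
Consider the augmented \v Cech complex of $NF'$ for an affine \'etale covering. By Lemma \ref{lem;bc} and (W2), it is a filtered colimit of complexes of faithfully flat descent. So it is exact, which implies (1).

Statement (2) is local. We may assume that $X=\Spec R$ is \'etale over $\A^n$ and that $Z$ is defined by $t_1,\dots,t_c$. By (1) and Lemma \ref{lem;bc}, the groups $H^*_Z(X,NF')$ are computed by the complex
\[NF'(R)\to\bigoplus_iNF'(R)\big[[t_i]^{-1}\big]\to\cdots\to NF'(R)\big[[t_1\cdots t_c]^{-1}\big].\]
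By Lemmas \ref{lem;bc} and \ref{lem;reg}, the sequence $[t_1],\dots,[t_c]$ is weakly regular on $NF'(R)$. Hence the complex has cohomology only in degree $c$.

Finally, the kernel and cokernel of $F'\to F$ lie in $\HIa$, and $N$ is exact. So (3) follows from Theorem \ref{thm;aff}.
\end{proof}

\section{Appendix}

We prove the two geometric lemmas used above.

\begin{lemma}\label{lem;def}
Let $R\to R'$ be a cover.
\begin{itemize}
\item[(1)] $R'$ is a direct factor of an algebra $R[x_1,\dots,x_n]/(g_1,\dots,g_n)$ in which each $g_i-x_i^e$ has total degree less than $e$, for some $e\ge2$.
\item[(2)] There are a cover $R[u]\to R''$ with $R''/u=R[x]/(g)$, and a monic polynomial $\delta\in R[u]$ of positive degree, such that $R''[1/\delta]$ is \'etale over $R[u,1/\delta]$.
\end{itemize}
\end{lemma}
\begin{proof}
Any algebra of the shape in (1) is free on the monomials whose exponents are all less than $e$.

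Write $R'=R[x]/(f_1,\dots,f_n)$ with $n\ge1$. Choose monic polynomials $h_i(x_i)\in(f)$ of the same large degree, and put $g_i=h_i(x_i)^2+f_i$. In $R[x]/(g)$ the ideal $(f)$ equals its square, so it is generated by an idempotent. This proves (1).

Over $R[u,v]$, consider the equations
\[g_i-x_i^e+\prod_{k=1}^e(x_i-vu^k)=0\qquad(1\le i\le n).\]
Substitute $x_i=vy_i$ and divide by $v^e$. The result is a system of the same shape over $R[u,v^{-1}]$, which reduces modulo $v^{-1}$ to $\prod_k(y_i-u^k)=0$. So the leading coefficient in $v$ of the discriminant is a power of the monic polynomial $\prod_{k<l}(u^l-u^k)$. Setting $v=u^L$ with $L$ large gives a cover of $R[u]$ with monic discriminant $\delta$.
\end{proof}

The next proof uses the contraction argument of \cite[\S6.7]{BLR}.

\begin{lemma}\label{lem;curve}
Let $B$ be a henselian local ring, $Y$ a smooth $B$-scheme of relative dimension one, and $x$ a point of the closed fibre $Y_0$. Then some affine open neighbourhood $Y'$ of $x$ admits a cover $Y'\to\A^1_B$ that is \'etale at $x$.
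\end{lemma}
\begin{proof}
By a limit argument we may assume $B$ noetherian, and by specializing we may assume $x$ closed. Shrink $Y$ so that it is affine and \'etale over $\A^1_B$, and so that $Y_0$ is irreducible. By Zariski's main theorem, $Y$ is open in a finite $\PP^1_B$-scheme $\overline Y$.

As $B$ is henselian, there is a nonempty effective Cartier divisor $D\subset Y$ that is finite over $B$. The maps $H^1(\overline Y,\sO((n-1)D))\to H^1(\overline Y,\sO(nD))$ are surjections of finite $B$-modules, hence bijective for large $n$. So some $\sO(nD)$ has a section that vanishes nowhere on $D$. This section and the canonical one define a morphism $\overline Y\to\PP^1_B$ whose fibre at infinity is $nD$.

Let $\overline Y\to\overline Y{}'\to\PP^1_B$ be the Stein factorization. The morphism is quasi-finite along $Y_0$, so a neighbourhood $U\subset Y$ of $Y_0$ is open in $\overline Y{}'$. The other components of the closed fibre of $\overline Y$ miss $D$ and are contracted. Hence $\overline Y{}'-U$ has finite closed fibre.

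Choose an ample line bundle $\mathcal L$ on $\overline Y{}'$ and a section $\sigma$ that vanishes on $\overline Y{}'-U$ but not at $x$. Then $\sigma$ has finitely many zeros in the closed fibre. For $n$ large, choose a section $\sigma'$ of $\mathcal L^n$ that is nonzero at these points, and such that $\sigma'/\sigma^n$ agrees to first order at $x$ with the given \'etale coordinate. Then $(\sigma':\sigma)$ is a finite morphism $\overline Y{}'\to\PP^1_B$. It restricts to a finite morphism $Y'=\{\sigma\ne0\}\to\A^1_B$ that is \'etale at $x$.

It remains to see that this is a cover. Write $\sO(Y')=B[u][x_1,\dots,x_r]/J$. Since $\Omega^1_{Y'/B}$ is trivial, $J/J^2\oplus\sO(Y')$ is free of rank $r+1$. Adding one more variable, sent to $0$, puts us in the situation of Remark \ref{rk;cover}.
\end{proof}

\end{document}
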